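\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Be}{\operatorname{Be}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\up}{\underline{\pi}}
\newcommand{\tX}{\widetilde{\mathcal X}}

\begin{document}
\title{Atiyah duality and the non-real points of a real variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We prove that for every smooth quasi-projective real variety $X$ of dimension $d\geq1$, the space $X(\C)\setminus X(\R)$ maps equivariantly to the antipodal sphere of dimension $2d+1-\alpha(d+1)$. The proof applies a new vanishing theorem for real motivic spectra to the unit of Atiyah duality. The same vanishing theorem gives a short proof of the immersion conjecture, independent of Cohen's. We also deduce the embedding conjecture for complex projective manifolds.
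\end{abstract}

\section*{Introduction}

For a closed smooth $n$-manifold $M$, Atiyah duality \cite{At} identifies the Thom spectrum $M^{-\tau}$ with the dual of $M_+$. Cohen \cite{C04} showed that this is an equivalence of ring spectra. The unit $S\to M^{-\tau}$ is a collapse map, and his construction of it begins with the choice of an embedding $M\hookrightarrow\R^k$.

How small $k$ can be is an old question. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. Building on work of Brown, Gitler and Peterson \cite{BG,BP}, Cohen \cite{C85} proved that $M$ immerses in $\R^{2n-\alpha(n)}$ for $n\geq2$. The embedding conjecture says that $M$ embeds in $\R^{2n-\alpha(n)+1}$. Brown \cite{Br} proved this up to cobordism. In the metastable range both are questions about equivariant maps to spheres: from the unit tangent bundle in the first case \cite{HH}, and from the space of pairs of distinct points in the second \cite{Ha}.

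Our main result settles the analogous existence question for pairs of \emph{conjugate} points.

\begin{theorem}\label{one}
Let $X$ be a smooth quasi-projective variety of dimension $d\geq1$ over $\R$. There is a continuous map
$$X(\C)\setminus X(\R)\longrightarrow S^{\,2d+1-\alpha(d+1)}$$
that takes complex conjugation to the antipodal map.
\end{theorem}

General position gives a map to $S^{2d}$. The closest earlier work is that of Benoist and Wittenberg \cite{BW}, for varieties without real points. They use the Wu relations to show that high powers of the Euler class vanish in cohomology. They ask how large the dimension of the sphere must be, and lower $2d$ by one in suitable dimensions. Theorem \ref{one} removes all the higher obstructions, and it allows real points.

Let $G=\mathbb Z/2$. Write $\Be$ for Betti realization from motivic spectra over $\R$ to $G$-spectra, and $\Phi$ for geometric fixed points. Call a $G$-spectrum $W$ \emph{$j$-small} if it is cofree and the direct sum of its underlying homotopy groups is a finite $2$-group concentrated in degrees $\leq j$. Then $\Phi W$ is the Tate spectrum $W^{tG}$. Theorem \ref{one} rests on the following statement.

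\begin{theorem}\label{two}
Let $Y$ be a connective motivic spectrum over $\R$. Suppose $Y$ is a finite iterated extension of spectra $\Sigma^{-l}U^\xi$, where $l\geq0$ and $\xi$ is a virtual vector bundle on a smooth variety $U$. Let $W$ be $j$-small, and let $n\geq1$ satisfy $\alpha(n)>j$. Then every map $\Be Y\to W$ induces the zero homomorphism
$$\pi_n\Phi\Be Y\longrightarrow\pi_nW^{tG}.$$
\end{theorem}

\begin{corollary}\label{three}
\textup{(a)} \textup{(Cohen)} Every closed smooth $n$-manifold with $n\geq2$ immerses in $\R^{2n-\alpha(n)}$.

\textup{(b)} Every complex projective manifold of real dimension $n>0$ embeds smoothly in $\R^{2n-\alpha(n)+1}$.
\end{corollary}

The statement of (a) is not new, but its proof is, and it uses neither Brown--Gitler spectra nor the spaces $BO/I_n$. We do \emph{not} prove the embedding conjecture for arbitrary manifolds. The obstacle is explained at the end of the paper.

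Two ideas are borrowed. The decompositions in section 2 are modelled on Bondarko's weight structures \cite{Bo}. Discarding anisotropic quadrics is Vishik's isotropic localization \cite{Vi}; its stable form over $\R$ has been studied by Tanania \cite{Ta}.

Section 1 treats motivic Thom spectra and approximates manifolds by varieties. Section 2 proves Theorem \ref{two}. In section 3 we apply it to the unit of Atiyah duality and prove Theorem \ref{one} and Corollary \ref{three}.

\section{The Thom spectrum $U^\xi$}

The functor $\Be$ preserves colimits and smash products. It sends a variety $U$ to $U(\C)$ and $\mathbb G_m$ to the sign sphere $S^\sigma$, and it has a right adjoint $\Sing$ \cite{HO}. We abbreviate $\Phi\Be$ to $\Phi$.

It is convenient to index the motivic spheres by
$$S(e,c)=S^{2e-c,\,e-c},\qquad E(e,c)=S(e,c)\wedge E.$$
Thus $S^1=S(1,1)$, $\mathbb G_m=S(0,-1)$, $\mathbb P^1=S(1,0)$, and $\Phi S(e,c)=S^e$. For a finitely generated field $F/\R$, the corresponding homotopy groups are written $\pi_{(e,c)}E(F)$.

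The index $e$ is the degree in Morel's homotopy $t$-structure \cite{Mo}, to which the word ``connective'' refers. We write $\up_eE$ for the homotopy modules of $E$, and call $c$ the weight. If $\xi$ has rank zero then $U^\xi$ is connective, since $\xi$ is Zariski locally trivial.

Let $H$ be the mod $2$ motivic cohomology spectrum, and $BP$ the motivic Brown--Peterson spectrum at $2$. We use the following results of Hopkins--Morel and Hoyois \cite{Ho}. The spectrum $BP$ is a retract of $MGL_{(2)}$. The groups $\pi_{(e,c)}BP(F)$ vanish for $c<0$, as do the groups $\pi_{(e,c)}H(F)$. Finally $H\simeq BP/(v_0,v_1,\dots)$, with $v_0=2$ and $v_k$ of degree $(2^k-1,0)$. Hence $H$ has an exhaustive increasing Koszul filtration with quotients
\begin{equation}\label{koszul}
F_mH/F_{m-1}H\simeq\bigvee_{|I|=m}BP\Big(\sum_{k\in I}2^k,\;m\Big),\qquad I\subset\{0,1,2,\dots\}.
\end{equation}
Moreover $\Be BP$ is the Real Brown--Peterson spectrum, so $\Phi BP\simeq H\F$ \cite{HO,HK}.

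\begin{definition}
A motivic spectrum $P$ is \emph{positive} if it is $2$-local and $\pi_{(e,c)}P(F)=0$ for all $F$, all $e$, and all $c\leq0$.
\end{definition}

Positive spectra are closed under colimits and extensions, and under shifts by $(e,c)$ with $c\geq0$.

\begin{lemma}\label{orth}
Let $P$ be positive.
\begin{enumerate}
\item $[\Sigma^{-l}U^\xi,P]=0$ for $U$ smooth and $l\geq0$.
\item $P\wedge X_+$ is positive for $X$ smooth and projective.
\item $[BP(e,c),\Sigma P]=0$ for $c\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By purity, the coniveau filtration of $[U^\xi,P]$ has quotients that are subquotients of sums of groups $\pi_{(e,0)}P(F)$, with $F$ a residue field of $U$. These vanish. The same applies to $\Sigma^lP$, which proves (1).

Motivic Atiyah duality \cite{Hu} identifies $P\wedge X_+$ with the spectrum of maps from $X^{-TX}$ to $P$. So (2) follows from (1).

For (3) we may take $e=c=0$ and replace $BP$ by $MGL$. This is a sequential colimit of Thom spectra $Y_m$ over Grassmannians. Both $[Y_m,\Sigma P]$ and $[\Sigma Y_m,\Sigma P]$ vanish by (1), so the Milnor sequence gives the result.
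\end{proof}

The next lemma lets us apply Theorem \ref{two} to manifolds. A manifold $M$ carries the trivial $G$-action. If $M$ maps to $X(\R)$ and $\xi$ is a virtual bundle on $X$, then $M^\xi$ denotes the Thom $G$-spectrum of the pullback of $\xi(\C)$.

\begin{lemma}\label{approx}
Let $X$ be a smooth affine real variety, $M$ a closed manifold, and $M\to X(\R)$ a continuous map. There is a cofiltered system of smooth affine $X$-schemes $U$, with compatible lifts $M\to U(\R)$, such that
$$\operatorname*{colim}_U\,[\Be U^\xi,W]^G_*\;\cong\;[M^\xi,W]^G_*$$
for every virtual bundle $\xi$ on $X$ and every $j$-small $W$.
\end{lemma}

\begin{proof}
The ring $A=C(M,\R)$ is an $\mathcal O(X)$-algebra. Write it as a quotient of a polynomial algebra over $\mathcal O(X)$, and let $A'$ be the henselization of that algebra along the kernel. Then $A'$ is a filtered colimit of smooth $\mathcal O(X)$-algebras $\mathcal O(U)$. Each homomorphism $\mathcal O(U)\to A$ is a continuous map $M\to U(\R)$.

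The spectrum $W$ has a finite filtration by shifts of $H\F$. By the Thom isomorphism and the Borel spectral sequence, it is therefore enough to show that
$$\operatorname*{colim}_U H^*(U(\C);\F)\longrightarrow H^*(M;\F)$$
is an isomorphism. By Artin's comparison theorem the left side is the \'etale cohomology of $A'\otimes\C$. By Gabber's theorem on henselian pairs \cite{Ga}, this is the \'etale cohomology of $B=C(M,\C)$.

Sending a prime of $B$ to the unique maximal ideal containing it defines a continuous map $r:\operatorname{Spec}B\to M$. The sets $r^{-1}(V)$, for $V$ a neighborhood of $x\in M$, are cofinal among the Zariski neighborhoods of $x$. So the stalk at $x$ of the derived direct image of $\F$ from the \'etale site is the \'etale cohomology of the local ring $B_x$. This is the ring of germs of continuous functions at $x$, which is henselian with residue field $\C$. Hence $r^*:H^*(M;\F)\to H^*_{\text{\'et}}(B;\F)$ is an isomorphism.

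The comparison map we are studying is induced by the morphism of sites that sends an \'etale $B$-scheme to its space of complex points over $M$. That morphism is a section of $r$, so the comparison map is inverse to $r^*$.
\end{proof}

\section{Connective covers and a proof of Theorem \ref{two}}

Let $K=\up_0H$ be the homotopy module of mod $2$ Milnor $K$-theory, and let $\rho=\{-1\}$, so that $K_*(\R)=\F[\rho]$. For a homotopy module $L$ put $L\langle s\rangle=L(0,-s)$. Its part of weight $w$ is $L_{s+w}$.

For $N\geq1$, let $Q_N$ be the projective quadric defined by a sum of $2^{N-1}+1$ squares. It is the norm quadric of $\rho^N$. Let $\tX_N$ be the cofiber of the map from its \v Cech simplicial scheme, with a disjoint basepoint, to the sphere. Set
$$\bar K_N=K/\ker\rho^N,\qquad Z_N=\operatorname{fiber}(H\to\bar K_N).$$
We need four known theorems.

\medskip\noindent
(A) (Voevodsky \cite{Vo}.) Mod $2$ motivic cohomology of weight $q$ is the truncation of \'etale cohomology in degrees $\leq q$. Equivalently, the cycle map $H(0,-t)\to\Sing(\Sigma^tH\F)$ is a connective cover, where $H\F$ is cofree. In particular $\up_e\Sing(\Sigma^tH\F)=K\langle t-e\rangle$.

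\medskip\noindent
(B) (Orlov--Vishik--Voevodsky \cite{OVV}.) For every field $F/\R$ the sequence
$$\bigoplus_{z}K_*(F(z))\xrightarrow{\ \mathrm{tr}\ }K_*(F)\xrightarrow{\ \rho^N\ }K_{*+N}(F)\longrightarrow K_{*+N}(F(Q_N))$$
is exact. Here $z$ runs over the closed points of $(Q_N)_F$.

\medskip\noindent
(C) (Kahn--Sujatha \cite{KS}.) In characteristic zero, every unramified class in $H^r(-;\mathbb Q/\mathbb Z(r-1))$ of the function field of a Pfister quadric comes from the ground field.

\medskip\noindent
(D) (Vishik \cite[Theorem 3.5]{Vi}.) If $\rho^N\neq0$ in $K_N(F)$, then $\pi_{**}(H\wedge\tX_N)(F)$ is free over $\bar K_N(F)$ on the monomials
$$r_0^{\epsilon_0}\cdots r_{N-2}^{\epsilon_{N-2}}\,r_{N-1}^m,\qquad \epsilon_k\in\{0,1\},\quad m\geq0.$$
Here $r_k$ has degree $(2^k,1)$. The $k$-th Milnor operation sends it to $1$, so it is compatible with field extensions.

\medskip
If $\rho^N=0$ in $K_N(F)$, then $Q_N$ has an $F$-point, and both $\bar K_N(F)$ and the groups in (D) vanish. There is exactly one monomial with each first degree $e\geq0$. Let $c_e$ be its number of factors. Then (D) says that the $e$-th Postnikov layer of $H\wedge\tX_N$ is
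\begin{equation}\label{layers}
\bar K_N(e,c_e),\qquad\text{where }\ \alpha(e)\leq c_e,\quad c_0=0,\quad c_e\to\infty.
\end{equation}

\begin{lemma}\label{sections}
If $r\geq N$ then $K_r(Q_N)=0$. If also $r\geq M\geq1$, then $(K/\rho^M)_r(Q_N)=0$.
\end{lemma}

\begin{proof}
The case $N=1$ of the first statement is clear, since $Q_1=\operatorname{Spec}\C$. In general $K_r(Q_N)$ is mod $2$ unramified cohomology, and $Q_N$ is stably birational to a Pfister quadric. By the Milnor conjecture, $K_r(Q_N)$ injects into unramified cohomology with coefficients in $\mathbb Q/\mathbb Z(r-1)$. The group $H^r(\R;\mathbb Q/\mathbb Z(r-1))$ is generated by the image of $\rho^r$, which vanishes in $\R(Q_N)$. Now apply (C).

By (B), $(K/\rho^M)_r(Q_N)$ injects into $K_r(Q_N\times Q_M)$. One of these two quadrics is a subquadric of the other, so each component of the product is stably birational to $Q_{\min(M,N)}$. The first statement applies.
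\end{proof}

\begin{proposition}\label{cover}
If $W$ is $j$-small, then $\tau_{\geq0}\Sing W$ has a finite filtration whose quotients are of the form $H(0,-t)$ or $Z_N(0,-t)$, with $t\leq j$.
\end{proposition}

\begin{proof}
Refine the Whitehead tower of $W$ to a tower $0=W_m\to\dots\to W_0=W$ in which $W_{i+1}\to W_i$ has cofiber $\Sigma^{t_i}H\F$, with $t_0\leq t_1\leq\dots\leq j$. Put $E_i=\Sing W_i$. By (A) there are exact sequences
$$\up_0E_i\to K\langle t_i\rangle\xrightarrow{\ \partial_i\ }\up_{-1}E_{i+1}\to\up_{-1}E_i\to K\langle t_i+1\rangle.$$
We prove two assertions by descending induction on $i$.
\begin{itemize}
\item[(i)] Either $\partial_i=0$, or $\ker\partial_i=(\ker\rho^N)\langle t_i\rangle$ for some $N\geq1$.
\item[(ii)] The module $\up_{-1}E_i$ has a finite decreasing filtration $F^l$, $l\geq i$. Each $F^l/F^{l+1}$ is a submodule either of $K\langle t_l+1\rangle$, or of $(K/\rho^M)\langle t_l+1\rangle$ with $1\leq M\leq t_l+1-t_i$.
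\end{itemize}

Assume (ii) for $i+1$. Put $t=t_i$ and $x=\partial_i(1)$, a section over $\R$ of weight $-t$. Since $K_*(F)$ is generated by symbols, $\partial_i$ is determined by $x$. If $x=0$ both assertions follow at once.

Otherwise choose $l$ with $x\in F^l$ and $x\notin F^{l+1}$, and put $N=t_l+1-t\geq1$. If $M\leq N$, then $(K/\rho^M)\langle t_l+1\rangle$ has no nonzero section over $\R$ of weight $-t$. So $F^l/F^{l+1}$ is a submodule of $K\langle t_l+1\rangle$, and the image of $x$ there is $\rho^N$. It follows that $\ker\partial_i\subset(\ker\rho^N)\langle t\rangle$.

Conversely, let $l'\geq l$ and put $r=t_{l'}+1-t$. Then $r\geq N$, and $r\geq M$ for any $M$ that occurs in the $l'$-th quotient. By Lemma \ref{sections}, that quotient has no sections over $Q_N$ of weight $-t$. Hence $x$ restricts to zero on $Q_N$, and $\partial_i$ vanishes on every field over which $Q_N$ has a point. Morphisms of homotopy modules commute with transfers, so (B) shows that $\partial_i$ kills $\ker\rho^N$. This proves (i).

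The image of $\partial_i$ therefore lies in $F^l$ and maps isomorphically onto the submodule $(\rho^NK)\langle t_l+1\rangle$ of $F^l/F^{l+1}$. Passing to the cokernel replaces this quotient by a submodule of $(K/\rho^N)\langle t_l+1\rangle$ and leaves the others unchanged. The exact sequence now gives (ii).

Finally, the cofiber of $\tau_{\geq0}E_{i+1}\to\tau_{\geq0}E_i$ maps to $\tau_{\geq0}\Sing(\Sigma^{t_i}H\F)=H(0,-t_i)$. This map is an isomorphism on $\up_e$ for $e\geq1$, and on $\up_0$ it is an isomorphism onto $\ker\partial_i$. By (i), the cofiber is $H(0,-t_i)$ or $Z_N(0,-t_i)$.
\end{proof}

Put $\tX=\operatorname{colim}_N\tX_N$ and $E^\natural=E\wedge\tX$. The functor $E\mapsto E^\natural$ is a smashing localization, and it inverts each map $E\to E\wedge\tX_N$. It preserves positivity, by Lemma \ref{orth}(2). It does not change $\Phi E$, because the quadrics have no real points.

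From now on fix $n$ and $j$ with $\alpha(n)>j$.

\begin{definition}
A motivic spectrum $E$ is \emph{good} if there is a cofiber sequence of $\natural$-local spectra $E'\to E^\natural\to E''$ such that $E''$ is positive, $\pi_n\Phi E'=0$, and $[E',\Sigma P^\natural]=0$ for every positive $P$.
\end{definition}

Positive spectra are good: take $E'=0$.

\begin{lemma}\label{ext}
If $E_1\to E\to E_2$ is a cofiber sequence with $E_1$ and $E_2$ good, then $E$ is good.
\end{lemma}

\begin{proof}
The composite $E_2'\to E_2^\natural\to\Sigma E_1^\natural\to\Sigma E_1''$ is null. So the first two maps lift to a map $E_2'\to\Sigma E_1'$. Let $E'$ be its fiber. Then $E'$ is an extension of $E_2'$ by $E_1'$. It maps to $E^\natural$, with cofiber an extension of $E_2''$ by $E_1''$. All three conditions pass to extensions.
\end{proof}

\begin{proposition}\label{good}
If $e\geq0$ and $\alpha(e)\leq c+j$, then $H(e,c)$, $Z_N(e,c)$ and $\bar K_N(e,c)$ are good.
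\end{proposition}

\begin{proof}
Call such a pair $(e,c)$ admissible. Since $\alpha$ is subadditive, admissibility is preserved by adding any $(e',c')$ with $e'\geq0$ and $\alpha(e')\leq c'$.

The homotopy groups of $H$, $Z_N$ and $\bar K_N$ over fields vanish in negative weights. So all three shifts are positive when $c\geq1$. We continue by descending induction on $c$, and assume $c\leq0$.

For $H(e,c)$, take $E'=(F_{-c}H)(e,c)^\natural$. By \eqref{koszul}, its cofiber is built from shifts of $BP^\natural$ of weight at least $1$, and so is positive. The spectrum $E'$ itself is a finite extension of wedges of spectra
$$BP\Big(e+\sum_{k\in I}2^k,\;c+|I|\Big)^\natural,\qquad c+|I|\leq0.$$
These satisfy the orthogonality condition, by Lemma \ref{orth}(3). The geometric fixed points of each have homotopy only in degree $e+\sum_{k\in I}2^k$. That degree is not $n$, because
$$\alpha\Big(e+\sum_{k\in I}2^k\Big)\leq\alpha(e)+|I|\leq c+j+|I|\leq j<\alpha(n).$$
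So $H(e,c)$ is good.

Next, $H\to\bar K_N$ factors through $H\wedge\tX_N$, so
$$Z_N^\natural\simeq\big(\tau_{\geq1}(H\wedge\tX_N)\big)^\natural.$$
By \eqref{layers}, the $(e,c)$-shift of $\tau_{\geq m}(H\wedge\tX_N)$ is positive for large $m$. The remaining layers are the spectra $\bar K_N(e+e',c+c_{e'})$ with $1\leq e'<m$. These pairs are admissible and $c_{e'}\geq1$, so the layers are good by induction. Lemma \ref{ext} shows that $Z_N(e,c)$ is good.

Finally $\bar K_N(e,c)$ is an extension of $Z_N(e+1,c+1)$ by $H(e,c)$, so it is good as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Put $E=\tau_{\geq0}\Sing W$. The pair $(0,-t)$ is admissible for $t\leq j$. So $E$ is good, by Propositions \ref{cover} and \ref{good} and Lemma \ref{ext}.

Since $Y$ is connective, a map $\Be Y\to W$ factors as $\Be Y\to\Be E\to W$ for some map $Y\to E$. By Lemma \ref{orth}(1), the composite $Y\to E^\natural\to E''$ is null. Hence $Y\to E^\natural$ lifts to $E'$. The homomorphism $\pi_n\Phi Y\to\pi_n\Phi E=\pi_n\Phi E^\natural$ then factors through $\pi_n\Phi E'=0$.
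\end{proof}

\section{Euler classes and a proof of Theorem \ref{one}}

Let $a:S^0\to S^\sigma$ be the Euler class. The cofiber sequence $EG_+\to S^0\to\widetilde{EG}$ gives boundary maps
$$\partial:\pi_p\Phi E=\pi^G_{p+q\sigma}(\widetilde{EG}\wedge E)\longrightarrow\pi^G_{p-1+q\sigma}(EG_+\wedge E).$$
We use a standard consequence of the fiberwise Freudenthal theorem \cite{Cr}. If $B$ is a finite free $G$-complex of dimension at most $2k-3$, and $a^k=0$ in the equivariant stable cohomotopy of $B$, then $B$ maps equivariantly to the antipodal sphere $S^{k-1}$.

\begin{lemma}\label{detect}
Let $E$ be a finite $G$-spectrum and $x\in\pi_V^G(EG_+\wedge E)$. Suppose that $x$ maps to zero in $\pi^G_V(EG_+\wedge W)$ for every map from $E$ to a $j$-small spectrum $W$. Then $a^kx=0$ whenever $k\geq1$ and $\dim V-k\leq j$.
\end{lemma}

\begin{proof}
The class $a^kx$ lies in the finitely generated group $\pi_0\big((S^{k\sigma-V}\wedge E)_{hG}\big)$. It is $2$-power torsion, since $a$ kills transfers and every class is a transfer after inverting $2$.

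Let $W$ be the cofree Postnikov truncation $\tau_{\leq j}(E/2^m)$. Since $\dim V-k\leq j$, truncation does not change this group for $E/2^m$. So $a^kx$ vanishes for $E/2^m$, and is therefore divisible by $2^m$. As $m$ is arbitrary, $a^kx=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
By resolution of singularities we may assume that $X$ is projective. Put
$$k=2d+2-\alpha(d+1),\qquad j=2d-k=\alpha(d+1)-2.$$
Let $M=X(\R)$, which may be empty. Let $\xi=d-TX$ and $V=d(1+\sigma)$, and let $Q$ be the cofiber of $M^\xi\to\Be X^\xi$. This is a finite free $G$-spectrum.

Let $B$ be the complement in $X(\C)$ of an open invariant tubular neighborhood of $M$. It is an equivariant deformation retract of $X(\C)\setminus M$. Equivariant Atiyah duality identifies the homotopy of $Q$ with the cohomotopy of $B$. The unit corresponds to the fundamental class $x\in\pi^G_VQ$. Since $\alpha(d+1)\leq d$, we have $\dim B=2d\leq2k-3$. So it suffices to prove $a^kx=0$. By Lemma \ref{detect}, it is enough to show that any map $z:Q\to W$, with $W$ $j$-small, kills $x$ in $\pi_V^G(EG_+\wedge W)$.

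The real locus lies in an affine open subset of $X$, namely the complement of the hyperquadric on which the sum of the squares of the homogeneous coordinates vanishes. Apply Lemma \ref{approx} to that subset. By the five lemma, there is a smooth $X$-scheme $U$ such that $z$ extends over $\Be\mathbf Q$, where $\mathbf Q$ is the cofiber of $U^\xi\to X^\xi$. If $M$ is empty, take $U$ empty.

The unit of motivic Atiyah duality is a map $S(d,0)\to X^\xi$ that realizes the fundamental class of $X(\C)$. Define
$$\mathbf C=\operatorname{cofiber}\big(S(d,0)\to\mathbf Q\big),\qquad C=\operatorname{cofiber}\big(x:S^V\to Q\big).$$
There is a map $C\to\Be\mathbf C$. Since $j<2d$ we have $\pi_V^GW=0$, so $z$ extends over $\Be\mathbf C$.

The spectrum $\mathbb G_m\wedge\mathbf C$ is connective. It is an iterated extension of $\Sigma^{-1}X^{\xi+1}$, $U^{\xi+1}$ and $S(d+1,0)$. The spectrum $S^\sigma\wedge W$ is $(j+1)$-small, and $j+1<\alpha(d+1)$. Theorem \ref{two} therefore applies with $n=d+1$, and shows that
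$$\pi_{d+1}\Phi C\to\pi_{d+1}\Phi\mathbf C\to\pi_{d+1}W^{tG}$$
is zero.

Now $\Phi Q=0$, so $\Phi C\simeq S^{d+1}$. The image of $x$ in $EG_+\wedge C$ has a tautological null-homotopy in $C$. This null-homotopy defines a class $g\in\pi^G_{V+1}(\widetilde{EG}\wedge C)=\pi_{d+1}\Phi C$ whose boundary $\partial g$ is the image of $x$, up to sign. Since $g$ maps to zero in $\pi_{d+1}W^{tG}$, the class $x$ maps to zero in $\pi_V^G(EG_+\wedge W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
(a) The cases $n=2,3$ are classical, so let $n\geq4$. Put $k=2n-\alpha(n)$. Then $2k>3n$. By Haefliger and Hirsch \cite{HH}, it suffices to find an equivariant map from the sphere bundle $B=S(\tau\otimes\sigma)$ to $S^{k-1}$. As $\dim B=2n-1\leq2k-3$, we need only show that $a^k=0$ on $B$.

The bundle $\tau$ is pulled back from the tautological bundle $\gamma$ on the smooth affine variety of idempotent matrices of rank $n$ and some large size. Put $\xi=n-\gamma$ and $V=n(1+\sigma)$. Then
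$$M^\xi=\Sigma^VM^{-\tau-\tau\otimes\sigma},\qquad\Phi M^\xi=\Sigma^nM^{-\tau}.$$
The unit of Atiyah duality is thus a class $u\in\pi_n\Phi M^\xi$.

Let $j=\alpha(n)-1$ and let $W$ be $j$-small. By Lemma \ref{approx}, any map $M^\xi\to W$ factors through some $\Be U^\xi$. By Theorem \ref{two} it kills $u$ in $\pi_nW^{tG}$. Hence it kills $\partial u\in\pi^G_{V-1}(EG_+\wedge M^\xi)$. Since $2n-1-k=j$, Lemma \ref{detect} gives $a^k\partial u=0$.

The disc bundle of $\tau\otimes\sigma$ gives a cofiber sequence
$$B^\xi\to M^\xi\to\Sigma^VM^{-\tau}.$$
The boundary of the unit in this sequence is the fundamental class $y\in\pi^G_{V-1}B^\xi$. The sequence maps to $EG_+\wedge M^\xi\to M^\xi\to\widetilde{EG}\wedge M^\xi$, and $y$ goes to $\partial u$. The map $B\to EG\times M$ is $(n-1)$-connected. The class $a^ky$ has total degree $j<n-1$, so $a^ky=0$. By Atiyah duality, $a^k=0$ on $B$.

(b) The case $n=2$ is classical, so let $n\geq4$. Let $M$ be the given projective manifold and $X$ its Weil restriction to $\R$. Then $X$ has dimension $n$, and $X(\C)\setminus X(\R)$ is $M\times M\setminus\Delta$ with the involution that exchanges the factors. Since $n$ is even, $\alpha(n+1)=\alpha(n)+1$. So Theorem \ref{one} gives an equivariant map to $S^{k-1}$ with $k=2n-\alpha(n)+1$. As $2k\geq3(n+1)$, Haefliger's theorem \cite{Ha} gives an embedding in $\R^k$.
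\end{proof}

\noindent\textbf{Remark.} For an arbitrary closed manifold, the embedding obstruction lies in a Thom spectrum over $(M\times M,\Delta)$ twisted by $\tau\times\tau$. On the diagonal this bundle is $\tau\otimes\C$, which is why part (a) holds for every $M$. Away from the diagonal it need not have a Real structure, and we do not know a motivic model for it that satisfies the hypotheses of Theorem \ref{two}.

\end{document}
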